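\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{defi}{Definition}
\newcommand{\F}{\mathcal F}
\newcommand{\tF}{\widetilde{\mathcal F}}
\newcommand{\E}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\CSP}{\#\mathrm{CSP}}
\newcommand{\even}{\#\mathrm{CSP}^{\mathrm{even}}}
\newcommand{\Trace}{\mathrm{Trace}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title{Weighted \#CSPs of Bounded Degree:\\ Effective Dichotomies Down to Degree Three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify non-negative weighted counting Constraint Satisfaction Problems under every degree bound $\Delta\ge3$. Let $\F$ be a finite set of non-negative algebraic functions on any finite domain. On instances where each variable occurs at most $\Delta$ times, $\CSP(\F)$ is in polynomial time if $\F$ satisfies a decidable condition, $\Delta$-balance, and is \#P-hard otherwise. The condition is different for each $\Delta$. Every hard case of the Bulatov--Grohe dichotomy for graph homomorphisms turns out to be hard on graphs of maximum degree $3$, which proves a conjecture of Dyer and Greenhill.

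We also give a decidable dichotomy for real weights under every bound $\Delta\ge4$, and show that the Cai--Chen dichotomy for complex weights holds under a degree bound depending on $\F$. The main hardness proof uses the Lie algebra of a group of gadgets where earlier proofs use parallel edges.
\end{abstract}

\section{Introduction}

Counting Constraint Satisfaction Problems (\#CSP) include counting the solutions of Boolean formulas, counting graph homomorphisms, and evaluating partition functions of spin systems. A problem is specified by a finite domain $D$ and a finite set $\F$ of functions on $D$. An instance applies functions from $\F$ to tuples of variables. The task is to sum the product of these constraints over all assignments.

For unrestricted instances the complexity is understood. Bulatov \cite{Bul} proved a dichotomy for relations, and Dyer and Richerby \cite{DR} reproved it and showed that it is decidable. Cai, Chen and Lu \cite{CCL} extended both results to non-negative weights, with a criterion called \emph{balance}. Cai and Chen \cite{CC} proved a dichotomy for complex weights. Liu and Meng \cite{LM1} recently showed that its criterion is decidable, and that it reduces to a single condition, Block Orthogonality.

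This paper concerns $\CSP_\Delta(\F)$, in which every variable occurs at most $\Delta$ times. Much less is known here. On the Boolean domain, degree $3$ is as hard as unbounded degree \cite{CLX}. On larger domains the known results concern graph homomorphisms, where $\F$ is a single symmetric matrix $A$. Each hard case remains hard under \emph{some} degree bound depending on $A$. This is due to Dyer and Greenhill \cite{DG} for $0$-$1$ matrices, to Govorov, Cai and Dyer \cite{GCD} for non-negative matrices, and to Cai and Govorov \cite{CG} for complex matrices. Dyer and Greenhill conjectured that the bound $3$ always suffices in the $0$-$1$ case. To our knowledge this has remained open, and no dichotomy over arbitrary domains was known for any prescribed bound $\Delta\ge3$.

There are two obstacles. The first is that the existing hardness proofs use many parallel edges, either for interpolation or to make a singular matrix invertible. At degree $3$ there is no room for them. The second is that the tractable languages change with $\Delta$, even for unweighted \#CSP (Section~\ref{sec:role}). So the criterion has to depend on $\Delta$.

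Our criterion is as follows. Take an instance of $\CSP_\Delta(\F)$ and some variables that occur exactly once, divided into two groups $\mathbf u$ and $\mathbf v$. Summing out the other variables gives a matrix $M(\mathbf u,\mathbf v)$. We call $\F$ \emph{$\Delta$-balanced} if, in every such matrix, any two rows are linearly dependent or have disjoint supports.

\begin{theo}[Main]\label{t:main}
Let $\Delta\ge3$ and let $\F$ be a finite set of non-negative algebraic functions. Then $\CSP_\Delta(\F)$ is in polynomial time if $\F$ is $\Delta$-balanced, and is \#P-hard otherwise. Given $\F$ and $\Delta$, it is decidable whether $\F$ is $\Delta$-balanced.
\end{theo}

Adding the binary equality relation to $\F$ makes $\CSP_3$ equivalent to the unrestricted problem. Thus Theorem~\ref{t:main} contains the dichotomy of \cite{CCL}, whose algorithm we use as a subroutine. The hardness proof also gives the Dyer--Greenhill conjecture, with weights. (The terms are defined in Section~\ref{sec:pre}.)

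\begin{theo}\label{t:gh}
If a symmetric non-negative algebraic matrix $A$ is not block-rank-$1$, then $Z_A(\cdot)$ is \#P-hard on simple bipartite graphs of maximum degree $3$.
\end{theo}

The bound $3$ is optimal, since paths and cycles are easy. Negative weights cost one more unit of degree.

\begin{theo}\label{t:real}
Let $\Delta\ge4$ and let $\F$ be a finite set of real algebraic functions. Then $\CSP_\Delta(\F)$ is in polynomial time or \#P-hard, according to a criterion that is decidable from $\F$ and $\Delta$.
\end{theo}

For complex weights we do not classify every degree bound. We prove the following statement, mainly by combining \cite{CC,CG,LM1}.

\begin{theo}\label{t:complex}
Let $\F$ be a finite set of complex algebraic functions. If $\F$ satisfies Block Orthogonality, then $\CSP(\F)$ is in polynomial time. Otherwise $\CSP_\Delta(\F)$ is \#P-hard for some $\Delta$.
\end{theo}

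The main new step is the hardness at degree $3$. We regard a small gadget as a positive definite gate $W$ on two wires. Wires can be arbitrarily long, so circuits of such gates have degree $3$. Interpolation supplies every algebraic matrix in the Zariski closure of the group generated by $W$ on eight wires. In the Lie algebra of this group we find an operator that changes a ``charge'' on each of four pairs of wires. We place copies of this operator and of its transpose on a torus. Conservation of charge then forces the first non-constant term of the trace to be a permanent times a factor $c$, and the reflection symmetry of the torus shows that $c>0$.

Several ingredients have precedents. Gram matrix gadgets appear in \cite{CCL}, and Lin and Wang \cite{LW} use an analogue of $\Delta$-balance for Boolean Holant problems. Cycles stand in for vertices of high degree in \cite{DG,GCD}. Closures of matrix groups are used for hardness by Li \cite{Li}, for Holant$^*$ on four elements, and by Liu and Meng \cite{LM3}, for quantum circuit amplitudes. Logarithms of positive definite gadgets are central to \cite{LM2}. Producing many-body operators by commutators is familiar from quantum universality proofs \cite{Llo}, and the proof that $c>0$ is a simple case of reflection positivity \cite{FILS}.

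\section{Preliminaries}\label{sec:pre}

All weights are algebraic. Reductions, written $\le$, are polynomial-time Turing reductions, and each one computes in a fixed number field. We use the following standard fact repeatedly.

\begin{itemize}
\item[(V)] If $\rho_1,\dots,\rho_N$ are distinct and nonzero, then the values $\sum_jc_j\rho_j^t$ at $N$ consecutive integers $t$ determine the $c_j$, by a Vandermonde system. Products of $m$ numbers from a fixed finite set take only $m^{O(1)}$ values, so for such $\rho_j$ the system can be solved in time polynomial in $m$ and the size of the data.
\end{itemize}

\subsection{Block-Rank-1 and Split Matrices}

A non-negative matrix is \emph{block-rank-$1$} if any two of its rows are linearly dependent or have disjoint supports. Equivalently, every $2\times2$ submatrix with at least three positive entries is singular. The property is preserved by deleting or repeating rows and columns, scaling them by positive numbers, and adding zero rows and columns.

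Let $B$ be a real positive semidefinite matrix. Form a graph on the indices of its nonzero rows, joining $x$ and $y$ when $B(x,y)\ne0$. The \emph{components} of $B$ are the principal submatrices on the connected components of this graph. We call $B$ \emph{split} if each component has rank $1$. Equivalently, $B=\sum_bw_bw_b^\top$ for nonzero vectors $w_b$ with disjoint supports.

\begin{itemize}
\item[(P1)] For $\ell\ge1$, the components of $B$ and $B^\ell$ have the same index sets and the same ranges, because each matrix is a polynomial in the other and they have the same kernel. If $B$ is non-negative and $\ell$ is at least its order, then the components of $B^\ell$ are entrywise positive.
\item[(P2)] $MM^\top$ is split if and only if any two rows of $M$ are linearly dependent or orthogonal. For non-negative $M$, this says that $M$ is block-rank-$1$.
\end{itemize}

We write $\circ$ for the entrywise product. For a symmetric matrix $A$ and a loopless multigraph $G$, let $Z_A(G)=\sum_\xi\prod_{uv\in E(G)}A(\xi(u),\xi(v))$, where $\xi$ assigns an index of $A$ to each vertex.

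\subsection{Weighted \#CSPs and Gadgets}

An instance $I$ of $\CSP(\F)$ has variables $x_1,\dots,x_n$ and a multiset of constraints $f(x_{i_1},\dots,x_{i_r})$ with $f\in\F$. Their product is $F_I(\mathbf x)$, and the output is $Z(I)=\sum_{\mathbf x\in D^n}F_I(\mathbf x)$. The \emph{degree} of a variable is its number of occurrences, counted with multiplicity. In $\CSP_\Delta(\F)$ all degrees are at most $\Delta$, and in $\even(\F)$ all degrees are even. We may assume that no function in $\F$ is identically zero.

A \emph{$\Delta$-gadget} is an instance of $\CSP_\Delta(\F)$ with a list of distinct variables of degree $1$, its \emph{terminals}. Its \emph{signature} is the function of the terminals obtained by summing $F_I$ over the other variables. Dividing the terminals into two nonempty groups gives a \emph{matrix of the gadget}. Substituting a $\Delta$-gadget for a constraint respects the degree bound $\Delta$.

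\subsection{Known Dichotomies}

A non-negative $\F$ is \emph{balanced} if, for every instance $I$ of $\CSP(\F)$ and every division of its variables into $\mathbf u,\mathbf v,\mathbf w$ with $\mathbf u,\mathbf v$ nonempty, the matrix $M(\mathbf u,\mathbf v)=\sum_{\mathbf w}F_I(\mathbf u,\mathbf v,\mathbf w)$ is block-rank-$1$.

\begin{theo}[\cite{CCL}]\label{t:ccl}
If $\F$ is non-negative and balanced, then $\CSP(\F)$ is in polynomial time. Balance is decidable.
\end{theo}

The procedure of \cite{CCL} tests a formally weaker form of balance. The two forms are equivalent without any complexity assumption \cite{LW}.

\begin{theo}[\cite{Lin,LM1}]\label{t:lin}
For every finite set $\F$ of complex algebraic functions, $\even(\F)$ is in polynomial time or \#P-hard, according to a decidable criterion.
\end{theo}

The dichotomy here is due to Lin, and its decidability to Liu and Meng.

\section{The Dichotomy and its Decidability}

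We derive Theorems~\ref{t:main}, \ref{t:gh} and \ref{t:real} from two lemmas whose proofs occupy Sections~\ref{sec:red}--\ref{sec:hard}.

\begin{defi}[$\Delta$-Balance]
A non-negative $\F$ is \emph{$\Delta$-balanced} if every matrix of every $\Delta$-gadget over $\F$ is block-rank-$1$.
\end{defi}

\begin{lemm}\label{l:hard}
Let $B$ be a real positive semidefinite matrix that is not split. Then $Z_B(\cdot)$ is \#P-hard on loopless multigraphs of maximum degree $4$. If $B$ is non-negative, maximum degree $3$ suffices.
\end{lemm}

\begin{proof}[Proof of Theorem~\ref{t:gh}]
By (P2), $B=A^2$ is not split. We have $Z_B(G)=Z_A(G')$, where $G'$ is obtained by subdividing every edge of $G$ once. The graph $G'$ is simple and bipartite, and its new vertices have degree $2$.
\end{proof}

\begin{lemm}\label{l:gadget}
Suppose that $\F$ is real and $\Delta\ge4$, or that $\F$ is non-negative and $\Delta\ge3$. If $M$ is a matrix of a $\Delta$-gadget and $MM^\top$ is not split, then $\CSP_\Delta(\F)$ is \#P-hard.
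\end{lemm}

\begin{proof}
Let the rows of $M$ correspond to $a$ terminals. Given a graph $G$, create $a$ variables for each vertex. For each edge $uv$, take two copies of the gadget. Identify their row terminals with the variables of $u$ and of $v$ respectively, and identify their column terminals with each other. The instance has value $Z_{MM^\top}(G)$, and each variable of $u$ has degree $\deg_G(u)$. Apply Lemma~\ref{l:hard}.
\end{proof}

A \emph{port} is a pair $\sigma=(f,i)$, where $f\in\F$ and $i$ is an argument position of $f$. Let $M_\sigma$ be the matrix of $f$ with rows indexed by argument $i$ and columns by the other arguments. Put $B_\sigma=M_\sigma M_\sigma^\top$. This is the signature of a $2$-gadget made of two copies of $f$. We call $\F$ \emph{split} if every $B_\sigma$ is split. The condition is automatic for unary $f$. For other $f$, $M_\sigma$ is a matrix of the gadget consisting of one constraint. So a $\Delta$-balanced $\F$ is split, by (P2).

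\begin{lemm}\label{l:red}
Let $\F$ be real and split, and let $\Delta\ge3$. From $\F$ and $\Delta$ one can compute a finite set $\tF$ of real functions, non-negative if $\F$ is, such that:
\begin{itemize}
\item[(A)] $\CSP_\Delta(\F)\le\even(\tF)$.
\item[(B)] If $\F$ is non-negative, then $\F$ is $\Delta$-balanced if and only if $\tF$ is balanced.
\item[(C)] If $\Delta\ge4$, then $\even(\tF)\le\CSP_\Delta(\F)$.
\end{itemize}
\end{lemm}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $\F$ is not $\Delta$-balanced, the problem is \#P-hard by (P2) and Lemma~\ref{l:gadget}. Otherwise $\F$ is split and $\tF$ is balanced by (B). Then (A) and Theorem~\ref{t:ccl} give a polynomial-time algorithm. To decide $\Delta$-balance, check that $\F$ is split and then that $\tF$ is balanced.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:real}]
If $\F$ is not split, the problem is \#P-hard by Lemma~\ref{l:gadget}. Otherwise it is equivalent to $\even(\tF)$ by (A) and (C), and Theorem~\ref{t:lin} applies.
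\end{proof}

\section{Tractability: Removing the Degree Bound}\label{sec:red}

In this section we prove Lemma~\ref{l:red}.

\subsection{The Reduced Language}

For each port $\sigma$ write $B_\sigma=\sum_{b\in D_\sigma}w_bw_b^\top$, where the $w_b$ are nonzero algebraic vectors with disjoint supports. Choose them non-negative if $\F$ is non-negative. The new domain $\widetilde D$ is the disjoint union of the sets $D_\sigma$. We say that the elements of $D_\sigma$ have \emph{sort} $\sigma$.

The vectors $w_b$, $b\in D_\sigma$, span the column space of $M_\sigma$. Hence every $r$-ary $f\in\F$ has a unique expansion
\begin{equation}\label{e:expand}
f(x_1,\dots,x_r)=\sum_{b_1,\dots,b_r}\tilde f(b_1,\dots,b_r)\prod_{i=1}^rw_{b_i}(x_i),\qquad b_i\in D_{(f,i)}.
\end{equation}
For each $\mathbf x$ at most one term is nonzero, so $\tilde f$ is non-negative if $\F$ is. For $1\le k\le\Delta$ and ports $\sigma_1,\dots,\sigma_k$, define
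\[
e_{\sigma_1,\dots,\sigma_k}(b_1,\dots,b_k)=\sum_{x\in D}\prod_{j=1}^kw_{b_j}(x),\qquad b_j\in D_{\sigma_j}.
\]
Extend all these functions by zero to arguments of other sorts. The set $\tF$ consists of the functions $\tilde f$ and $e_{\sigma_1,\dots,\sigma_k}$.

\subsection{From $\F$ to $\tF$}

Let $I$ be a $\Delta$-gadget with terminals $x_1,\dots,x_r$, where $r\ge0$. Variables of degree $0$ only contribute a positive constant, so assume there are none. Build an instance over $\tF$ with one variable for each \emph{occurrence} of a variable in $I$. Replace each constraint $f$ by $\tilde f$. For each non-terminal variable of $I$, occurring at ports $\sigma_1,\dots,\sigma_k$, apply $e_{\sigma_1,\dots,\sigma_k}$ to its occurrences.

Let $\tilde g$ be obtained by summing out all variables except the occurrences of the terminals. By \eqref{e:expand}, the signature of $I$ is
\begin{equation}\label{e:sig}
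g(x_1,\dots,x_r)=\sum_{b_1,\dots,b_r}\tilde g(b_1,\dots,b_r)\prod_{j=1}^rw_{b_j}(x_j).
\end{equation}
When $r=0$ every new variable has degree $2$, which proves (A).

Each $b_j$ in \eqref{e:sig} ranges over a single sort. So for non-negative $\F$, a matrix of $g$ and the corresponding matrix of $\tilde g$ differ only by repetition of rows and columns, positive scaling, and zero rows and columns. One is block-rank-$1$ exactly when the other is. In particular, if $\tF$ is balanced then $\F$ is $\Delta$-balanced.

\subsection{From $\tF$ to $\F$}

Let $J$ be an instance over $\tF$, with $r$ of its variables designated as outputs. If some variable occurs in positions of two different sorts, then $F_J=0$. Variables of degree $0$ only scale the result or repeat rows and columns. We therefore assume that each variable $y$ occurs and has one sort $\sigma(y)$. Let $k_y$ be its degree, plus $1$ if it is an output.

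For (B) put $\delta=3$. For (C) put $\delta=4$; in that case $r=0$ and every $k_y$ is even. For each odd $\theta\ge1$ we build a $\Delta$-gadget $I_\theta$ over $\F$.
\begin{enumerate}
\item Replace $y$ by a cycle of $\theta k_y/(\delta-2)$ variables, with consecutive ones joined by the gadget $B_{\sigma(y)}$. A cycle of length one is a loop. Give each cycle variable $\delta-2$ further slots, for a total of $\theta k_y$. Reserve $k_y$ slots as \emph{legs}, and join the others in pairs by copies of $B_{\sigma(y)}$.
\item Replace each constraint $\tilde f$ by $f$, using one leg of $y$ for each occurrence of $y$.
\item Replace each constraint $e_{\sigma_1,\dots,\sigma_k}$ by a new variable, joined by $B_{\sigma_j}$ to a leg of the $j$th argument for each $j$. This variable has degree $k\le\Delta$.
\item Join the last leg of each output $y$ to a new terminal by $B_{\sigma(y)}$.
\end{enumerate}

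Expand every $B_\sigma$ as $\sum_bw_bw_b^\top$, and every $f$ by \eqref{e:expand}. A cycle variable now meets $\delta$ vectors $w_b$ of one sort. Summing over this variable gives $0$ unless the $\delta$ labels $b$ agree, and then it gives
\[
\gamma(b)=\sum_{x\in D}w_b(x)^\delta>0.
\]
The cycle is connected, so all labels belonging to $y$ have a common value $b_y$. Summing over a variable from step 3 gives back its constraint $e$. Thus the signature of $I_\theta$ is given by \eqref{e:sig}, with $\tilde g$ replaced by
\begin{equation}\label{e:theta}
\tilde g_\theta=\sum_{\text{non-outputs}}F_J(\mathbf b)\,\rho(\mathbf b)^\theta,\qquad\rho(\mathbf b)=\prod_y\gamma(b_y)^{k_y/(\delta-2)}>0.
\end{equation}

Suppose $\F$ is $\Delta$-balanced, and divide the outputs into two nonempty groups. The resulting matrix of $\tilde g_\theta$ is block-rank-$1$ for every odd $\theta\ge1$. Its zero pattern is the same for all real $\theta$. A $2\times2$ minor with at least three positive entries has the form $\sum_jc_j\rho_j^\theta$ with $\rho_j>0$, and it vanishes for all odd $\theta\ge1$. By (V) it vanishes at $\theta=0$ too. So the matrix of $\tilde g_0$ is block-rank-$1$. Hence $\tF$ is balanced, which completes (B).

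For (C), $\rho$ takes polynomially many values. By (V), the numbers $Z(I_1),Z(I_3),\dots$ determine $\tilde g_0=Z(J)$ in polynomial time. This proves Lemma~\ref{l:red}.

\section{Hardness: Traces of Circuits}\label{sec:trace}

Let $U=\R^q$. A \emph{gate} is a real algebraic operator on $U^{\otimes k}$ for some $k$. A \emph{circuit} on $n$ wires is a sequence of gates, each applied to an ordered tuple of distinct wires. Its \emph{value} is the trace of their product on $U^{\otimes n}$. For a finite set $\mathcal W$ of gates, $\Trace(\mathcal W)$ is the problem of computing this value.

Call a gate $W$ on $U\otimes U$ \emph{rigid} if $A\otimes I$ commutes with $W$ only when $A$ is a scalar matrix.

\begin{lemm}\label{l:trace}
If $q\ge2$ and $W$ is symmetric, positive definite and rigid, then $\Trace(W)$ is \#P-hard.
\end{lemm}

We fix such a $W$ for the rest of the section.

\subsection{The Closure of a Gate}

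Let $\mathcal M$ be the monoid generated by all placements of $W$ on eight wires. Let $\mathbb G$ be its Zariski closure in $\mathrm{GL}(U^{\otimes8})$. That is, $\mathbb G$ consists of the real invertible matrices at which every polynomial vanishing on $\mathcal M$ vanishes.

Like $\mathcal M$, the set $\mathbb G$ is closed under products and transposition. For $Y\in\mathbb G$, the chain $\mathbb G\supseteq Y\mathbb G\supseteq Y^2\mathbb G\supseteq\cdots$ of Zariski closed sets stabilizes, so $Y^{-1}\in\mathbb G$. Thus $\mathbb G$ is a closed subgroup of $\mathrm{GL}(U^{\otimes8})$. By the closed subgroup theorem,
\[
\g=\{Y:\exp(tY)\in\mathbb G\text{ for all }t\in\R\}
\]
is a vector space closed under commutators. It is also closed under transposition and under conjugation by $\mathbb G$.

\begin{lemm}\label{l:closure}
If $X\in\mathbb G$ has algebraic entries and $W\in\mathcal W$, then $\Trace(\mathcal W\cup\{X\})\le\Trace(\mathcal W)$.
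\end{lemm}

\begin{proof}
Consider a circuit with $m$ copies of $X$. Replacing all of them by a matrix $Y$ gives a value $P(Y)$, where $P$ is a homogeneous polynomial of degree $m$. Let $\nu(Y)$ be the vector of all monomials of degree $m$ in the entries of $Y$. Its dimension is $m^{O(1)}$, and $P(Y)$ is linear in $\nu(Y)$.

We build a list of words in the generators of $\mathcal M$, starting with the empty word. Whenever $w$ is listed, $h$ is a generator, and $\nu(hw)$ lies outside the span of the listed vectors, add $hw$. The number and the lengths of the words are bounded by the dimension, so this takes polynomial time.

For fixed $h$, the vector $\nu(hY)$ is a linear function of $\nu(Y)$. Hence the final span contains $\nu(w)$ for every $w\in\mathcal M$. A linear functional that vanishes on this span defines a polynomial vanishing on $\mathcal M$, and therefore at $X$. So we can solve $\nu(X)=\sum_wc_w\nu(w)$ over the listed words. Then $P(X)=\sum_wc_wP(w)$, and each $P(w)$ is an oracle query.
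\end{proof}

\subsection{An Operator with Four Charges}

A \emph{register} is an ordered pair of wires. Let $\E=\End(U\otimes U)$, with inner product $\langle Y,Y'\rangle=\tr(YY'^\top)$. Conjugation by $W$ is diagonalizable on $\E$, with positive algebraic eigenvalues. Thus
\[
\E=\bigoplus_{\mu>0}\E_\mu,\qquad\E_\mu=\{Y:WYW^{-1}=\mu Y\}.
\]
We call $\mu$ the \emph{charge}. We have $\E_\mu\E_\nu\subseteq\E_{\mu\nu}$ and $\E_\mu^\top=\E_{1/\mu}$. Only finitely many $\E_\mu$ are nonzero, so an operator of charge $\mu\ne1$ is nilpotent. Group the eight wires into registers $0,1,2,3$, so that $\g\subseteq\E^{\otimes4}$.

\begin{lemm}\label{l:charge}
There are $\mu_0,\dots,\mu_3\ne1$ and a nonzero $Q\in\g\cap(\E_{\mu_0}\otimes\dots\otimes\E_{\mu_3})$ with algebraic entries.
\end{lemm}

\begin{proof}
Let $W=\sum_\lambda\lambda\Pi_\lambda$ be the spectral decomposition. The eigenvalues generate a free abelian multiplicative group, with a basis $\beta_1,\dots,\beta_s$. Write $\lambda=\prod_k\beta_k^{n_k(\lambda)}$ and put $K_k=\sum_\lambda n_k(\lambda)\Pi_\lambda$. These matrices are algebraic, and $\log W=\sum_k(\log\beta_k)K_k$.

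Every placement of $K_k$ on two wires belongs to $\g$. To see this, take a polynomial vanishing on $\mathcal M$, and evaluate it at that placement of $\sum_\lambda z_\lambda\Pi_\lambda$. The resulting polynomial in $z$ vanishes at $z_\lambda=\lambda^t$ for all integers $t\ge1$. Group its monomials by their value at $z_\lambda=\lambda$. By (V), the coefficients in each group sum to zero. Monomials in one group also agree at $z_\lambda=\exp(t\,n_k(\lambda))$, because $n_k$ is a homomorphism. So the polynomial vanishes at $\exp(tK_k)$ for all real $t$.

Let $\mathcal L=\End(U)\otimes I+I\otimes\End(U)$. Suppose $\log W=A\otimes I+I\otimes A'$. Then $A\otimes I$ commutes with $W$, so $A$ is scalar. But then every operator on the first wire commutes with $W$, which contradicts rigidity since $q\ge2$. Hence some $K=K_k$ lies outside $\mathcal L$.

Let $\psi(A)$ be the component of $A\otimes I$ in $\bigoplus_{\mu\ne1}\E_\mu$. By rigidity, the kernel of $\psi$ consists of the scalars. So the kernel of $\psi\otimes\psi$ is $\mathcal L$. Consequently, when $K$ is placed on the first wires of two registers, it has a nonzero component
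\[
X\in\E_\mu\otimes\E_\nu\qquad\text{for some }\mu,\nu\ne1.
\]
The projection onto this component is a polynomial, with algebraic coefficients, in the conjugations by $W$ on the two registers. These conjugations preserve $\g$. Therefore $X$ is algebraic, and its placement $X_{0j}$ on registers $0$ and $j$ lies in $\g$ for $j=1,2,3$.

Write $X=\sum_aE_a\otimes E'_a$, with nonzero $E_a\in\E_\mu$ and linearly independent $E'_a\in\E_\nu$. Define
\[
Q=\big[[X_{01},X_{02}^\top],X_{03}\big]=\sum_{a,b,c}\big[[E_a,E_b^\top],E_c\big]\otimes E'_a\otimes E_b'^\top\otimes E'_c .
\]
Then $Q\in\g$, and its charges are $\mu,\nu,1/\nu,\nu$. The matrix $E=E_1$ is nonzero and nilpotent, so it is not normal. Hence
\[
\big\langle[[E,E^\top],E],\,E\big\rangle=\big\|[E,E^\top]\big\|^2>0 .
\]
The term with $a=b=c=1$ is therefore nonzero, and $Q\ne0$ by linear independence.
\end{proof}

Since $Q$ is nilpotent, $\exp(Q)$ and $\exp(Q^\top)$ are algebraic elements of $\mathbb G$. Applying Lemma~\ref{l:closure} twice, we may use both as gates.

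\subsection{Reduction from the Permanent}

Computing the permanent of an $n\times n$ matrix $P$ with entries in $\{0,1\}$ is \#P-hard \cite{Val}. By padding we assume that $n\ge3$ is odd, and we put $L=n+1$.

Consider the torus grid on $\mathbb Z_L\times\mathbb Z_L$. The west and north neighbours of $(i,j)$ are $(i,j-1)$ and $(i-1,j)$. For each vertex $v$ we specify a set $S_v\subseteq\{0,1\}^4$ of allowed labels on its west, east, north and south edges. For $i,j\ne0$, let
\[
S_{(0,0)}=\{0000\},\qquad S_{(i,0)}=\{1000\},\qquad S_{(0,j)}=\{0010\},
\]
and let $S_{(i,j)}$ consist of the four strings $aabb$, together with $0101$ if $P_{ij}=1$. Along each nonzero row or column, the label starts at $0$ and ends at $1$. It changes only from $0$ to $1$, at a vertex using $0101$. So the edge labellings allowed at every vertex correspond to the permutations counted by $\operatorname{per}(P)$.

Call $(i,j)$ black if $i+j$ is even, and white otherwise. Give the edge from $(i,j)$ to $(i,j+1)$ the \emph{type} $j\bmod2$. Give the edge from $(i,j)$ to $(i+1,j)$ the type $2+(i\bmod2)$. As $L$ is even, every edge joins a black vertex to a white one, and each vertex meets one edge of each type.

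Create two registers $(e,0)$ and $(e,1)$ for each edge $e$. For $x\in S_v$, let $Q_{v,x}$ be $Q$ if $v$ is black and $Q^\top$ if $v$ is white. Its $k$th tensor factor acts on the register $(e,x_e)$, where $e$ is the edge of type $k$ at $v$. Fix an order of the factors and put
\[
p(t)=\tr\Bigg(\prod_{v\text{ black}}\ \prod_{x\in S_v}\exp(tQ_{v,x})\ \prod_{v\text{ white}}\ \prod_{x\in S_v}\exp(tQ_{v,x})\Bigg).
\]
This is a polynomial of degree $O(L^2)$. For an integer $t\ge0$ it is the value of a circuit, since $\exp(tQ)=\exp(Q)^t$. So the oracle gives us all its coefficients.

Expand the exponentials, and consider a term with nonzero trace. Let $e$ be an edge of type $k$. Suppose the register $(e,s)$ is acted on $a$ times by the black end of $e$ and $a'$ times by the white end. Conjugating by $W$ on this register multiplies the term by $\mu_k^{a-a'}$ and preserves its trace. As $\mu_k$ is positive and not $1$, we get $a=a'$.

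Summing over $s$ shows that adjacent vertices contribute equally many factors. The torus is connected, so in a term of degree $L^2$ every vertex contributes exactly one factor $Q_{v,x}$. Moreover, the two ends of each edge choose the same register. These terms therefore correspond to the allowed labellings.

Each such term uses one register per edge. It leaves $2L^2$ registers untouched, and each of those contributes $q^2$ to the trace. Up to renaming registers all the terms are the same, so
\begin{equation}\label{e:coef}
[t^{L^2}]\,p(t)=q^{4L^2}\,c\,\operatorname{per}(P),\qquad c=\Big\langle\bigotimes_{v\text{ black}}Q,\ \bigotimes_{v\text{ white}}Q\Big\rangle .
\end{equation}
The inner product is taken in $\bigotimes_e\E$, and $c$ depends only on $L$.

It remains to show that $c\ne0$. In an orthonormal basis of $\E$, regard $Q$ as a real array with four indices. Then $c$ is the contraction of the torus with a copy of this array at each vertex, where index $k$ lies on the edge of type $k$. Let $Q_{\alpha\beta}$ be the matrix obtained by fixing indices $2$ and $3$ to $\alpha$ and $\beta$. Along a row, the types $0$ and $1$ alternate. Contracting the horizontal edges of any row thus gives the same matrix
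\[
R(\boldsymbol\alpha,\boldsymbol\beta)=\tr\big(Q_{\alpha_1\beta_1}Q_{\alpha_2\beta_2}^\top\cdots Q_{\alpha_{L-1}\beta_{L-1}}Q_{\alpha_L\beta_L}^\top\big).
\]
Between successive rows the types $2$ and $3$ alternate, so $c=\tr\big((RR^\top)^{L/2}\big)$. Choose $\alpha,\beta$ with $Q_{\alpha\beta}\ne0$. The entry of $R$ with all $\alpha_j=\alpha$ and all $\beta_j=\beta$ is $\tr\big((Q_{\alpha\beta}Q_{\alpha\beta}^\top)^{L/2}\big)>0$. Hence $R\ne0$ and $c>0$.

Running the same computation with $S_v=\{0000\}$ for every $v$ yields $q^{4L^2}c$. Dividing \eqref{e:coef} by this number gives $\operatorname{per}(P)$, and proves Lemma~\ref{l:trace}.

\section{Proof of Lemma~\ref{l:hard}}\label{sec:hard}

Our graphs will have no isolated vertices, so we may delete the zero rows and columns of $B$. Let $\ell$ be the order of what remains. We define a matrix $C$ and a gadget for it.
\begin{itemize}
\item \emph{Non-negative case.} Replace $B$ by $B^\ell$, which amounts to replacing edges by paths. By (P1), the new $B$ is not split and its components are entrywise positive. Put $C=B$, realized by one edge.
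\item \emph{Real case.} Put $C=(B\circ B)^\ell$, realized by a path of $\ell$ double edges.
\end{itemize}
In both cases the components of $C$ are entrywise positive, and they have the same index sets as those of $B$. Let $U_1,\dots,U_h$ be the ranges of the components of $B$, with $\dim U_1\ge2$. Let $b_s$ be column $s$ of $B$, and put
\[
W_i=\sum_{s,t\text{ in component }i}C(s,t)\;b_sb_s^\top\otimes b_tb_t^\top .
\]
We view $W_i$ as a gate on $U_i\otimes U_i$, in an algebraic orthonormal basis of $U_i$. It is positive definite, because the vectors $b_s\otimes b_t$ span $U_i\otimes U_i$ and their coefficients are positive.

\begin{lemm}\label{l:rigid}
Each $W_i$ is rigid.
\end{lemm}

\begin{proof}
Restrict to component $i$ and drop the index. Let $U^{(2)}$ be the span of the vectors $u\circ u'$ with $u,u'\in U$, and let
\[
S_z=\sum_sz(s)\,b_sb_s^\top=B\operatorname{diag}(z)B .
\]
For $u,u'\in U$, applying the functional $Y\mapsto u^\top Yu'$ to the second factor of $W$ gives $S_z$ with $z=C(Bu\circ Bu')$. So if $A\in\End(U)$ and $A\otimes I$ commutes with $W$, then $A$ commutes with $S_z$ for all $z\in C\,U^{(2)}$.

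\emph{Non-negative case.} If $p$ is a positive vector, the map $u\mapsto B(p\circ u)$ is a bijection of $U$. Indeed, if $B(p\circ u)=0$, then $p\circ u\perp U$, so $\langle u,p\circ u\rangle=0$ and $u=0$. Taking $p$ to be a column of $B$ shows that $C\,U^{(2)}=U$.

For this $p$, the matrix $S_p$ is entrywise positive. Its Perron vector $v$ is positive, lies in $U$, and has a simple eigenvalue. Hence $Av=\alpha v$ for some $\alpha$, and $AS_zv=\alpha S_zv$ for all $z\in U$. Since $Bv$ is positive, the vectors $S_zv=B(Bv\circ z)$ exhaust $U$. So $A=\alpha I$.

\emph{Real case.} The spectral decomposition of $B$ shows that $B\circ B$ is positive semidefinite with range $U^{(2)}$. Thus $C\,U^{(2)}=U^{(2)}$. Also $S_z=0$ when $z\perp U^{(2)}$. Therefore $A$ commutes with every $S_z$, and in particular with each $b_sb_s^\top$.

It follows that $Ab_s=\alpha_sb_s$ and $A^\top b_s=\alpha_sb_s$ for some $\alpha_s$. Then $\alpha_s=\alpha_t$ whenever $\langle b_s,b_t\rangle=B^2(s,t)\ne0$. By (P1), $B^2$ has a single component, so all the $\alpha_s$ are equal. The $b_s$ span $U$, so $A$ is scalar.
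\end{proof}

By Lemmas~\ref{l:trace} and \ref{l:rigid}, $\Trace(W_1)$ is \#P-hard. We reduce it to $Z_B(\cdot)$ in three steps. For a circuit $\Omega$ of two-wire gates, let $z_i(\Omega)$ be its value when every gate is $W_i$. We may assume that $\Omega$ has $n\ge2$ wires.

First suppose that the gates of $\Omega$ connect all its wires. For each gate, create two vertices, one on each of its wires, and join them by the gadget for $C$. On each wire, join cyclically consecutive vertices by a path of length two. (A vertex that is alone on its wire is joined to itself in this way.) The resulting graph $G_\Omega$ has no loops. Its maximum degree is $3$ in the non-negative case and $4$ in the real case.

Summing over the middle vertex of a path gives $\langle b_s,b_{s'}\rangle$, where $s,s'$ are the values at its ends. These are the inner products that arise when the trace is expanded using the definition of $W_i$. Since $G_\Omega$ is connected, a nonzero assignment stays in one component. Hence
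\[
Z_B(G_\Omega)=\sum_iz_i(\Omega).
\]

Next let $\Omega$ be arbitrary. For $j=1,\dots,n-1$ in turn, append $t$ gates on the wires $(j,j+1)$. For $t\ge1$ the new circuit $\Omega_t$ connects all wires. We have $\sum_iz_i(\Omega_t)=\sum_\rho c_\rho\rho^t$ for all $t\ge0$, where $\rho$ ranges over products of $n-1$ eigenvalues of some $W_i$. These products are positive, so (V) recovers the value at $t=0$, which is $\sum_iz_i(\Omega)$.

Finally we isolate $z_1$. Under disjoint union, circuits form a monoid on which every $z_i$ is multiplicative. Distinct multiplicative functions are linearly independent, by Dedekind's lemma (which is used similarly in \cite{LM1}). So there are finitely many fixed circuits $\Omega^{(k)}$ and algebraic constants $c_k$ such that $\sum_kc_kz_i(\Omega^{(k)})$ is $1$ if $z_i=z_1$ as functions, and $0$ otherwise. Then
\[
\sum_kc_k\sum_iz_i\big(\Omega\sqcup\Omega^{(k)}\big)=\big|\{i:z_i=z_1\}\big|\cdot z_1(\Omega).
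\]
This computes $z_1(\Omega)$ and proves Lemma~\ref{l:hard}.

\section{Proof of Theorem~\ref{t:complex}}

We recall the condition from \cite{CC}. Let $F$ be a function of arity $n\ge2$ obtained from an instance of $\CSP(\F)$ by summing out some variables. View it as a $|D|^{n-1}\times|D|$ matrix. A \emph{purification} of $F$ is, up to a scalar, a matrix $\varphi(F)$. Here $\varphi$ is applied entrywise, $\varphi(0)=0$, and on nonzero values $\varphi$ is a certain multiplicative homomorphism whose values are positive rationals times roots of unity. We need no other property of $\varphi$.

\emph{Block Orthogonality} requires two things of every such $\varphi(F)$.
\begin{enumerate}
\item The matrix $|\varphi(F)|$ of absolute values is block-rank-$1$.
\item If $x,y$ are linearly independent rows with $|x|$ and $|y|$ proportional, then $\sum_jx_j\overline{y_j}=0$ over each level set of $|x|$.
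\end{enumerate}
By \cite[Theorem 1.1]{LM1}, this condition implies the full tractability criterion of \cite{CC}, so that $\CSP(\F)$ is in polynomial time.

Suppose that it fails for $F$, and let $A=\left(\begin{smallmatrix}0&F\\F^\top&0\end{smallmatrix}\right)$. We first repeat an argument of \cite{CC}, to check that it proves hardness of $Z_A(\cdot)$ itself. Replacing edges by parallel edges and using (V), we can count the assignments of each nonzero weight. Hence applying a multiplicative homomorphism to the entries of a matrix never makes the problem harder. This covers both $\varphi$ and the absolute value. Put $A'=\varphi(A)$. If condition 1 fails, then $Z_{|A'|}(\cdot)$ is \#P-hard by Theorem~\ref{t:gh}.

Otherwise let $x,y$ violate condition 2. On their common support, write $x_j=a_j\xi_j$ and $y_j=\kappa a_j\eta_j$, with $a_j,\kappa>0$ and roots of unity $\xi_j,\eta_j$. Let $m$ be a positive even multiple of the orders of these roots, and put
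\[
H(u,v)=\Big(\sum_jA'(u,j)A'(v,j)^{m-1}\Big)\Big(\sum_jA'(u,j)^{m-1}A'(v,j)\Big).
\]
This symmetric matrix is realized by an edge gadget, so $Z_{|H|}\le Z_H\le Z_{A'}\le Z_A$. Its principal submatrix on $x,y$ is
\[
\begin{pmatrix}N^2&\kappa^m|s|^2\\\kappa^m|s|^2&\kappa^{2m}N^2\end{pmatrix},\qquad N=\sum_ja_j^m,\qquad s=\sum_ja_j^m\xi_j\overline{\eta_j}.
\]
The rows are independent, so $|s|<N$. The sum over some level set is nonzero, so by (V) we can choose $m$ with $s\ne0$. Then $|H|$ is not block-rank-$1$, and Theorem~\ref{t:gh} applies again.

Thus $Z_A(\cdot)$ is \#P-hard. Cai and Govorov \cite[Theorem 1.1]{CG} prove that, for a symmetric algebraic complex $A$, either $Z_A(\cdot)$ is in polynomial time or it is \#P-hard on graphs of maximum degree $\Delta_0$, for some $\Delta_0$. In the first case we would have $\mathrm{FP}=\#\mathrm P$, and every problem would be \#P-hard. So we may assume the second case.

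It suffices to treat connected graphs $G$ with at least one edge. If $G$ is not bipartite, then $Z_A(G)=0$. Otherwise $Z_A(G)$ is a sum of two terms, according to which side of $G$ receives the row indices of $F$. Each term is the value of an instance of $\CSP(\F)$: use $n-1$ variables for each vertex on that side, one variable for each vertex on the other side, and a copy of the instance defining $F$ for each edge. If the defining instance has maximum degree $k$, all degrees are at most $k\Delta_0$. This proves Theorem~\ref{t:complex}.

\section{The Role of the Degree Bound}\label{sec:role}

Xia \cite{Xia} gave complex matrices whose problems become hard at any prescribed degree. Theorem~\ref{t:gh} excludes this for one symmetric non-negative matrix. For sets of relations it does occur, so the criteria in Theorem~\ref{t:main} are all different.

\begin{lemm}
For every $\Delta\ge3$ there is a finite set $\F$ of binary relations that is $\Delta$-balanced but not $(\Delta+1)$-balanced.
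\end{lemm}

\begin{proof}
Let $D$ contain one copy of each odd-parity string in $\{0,1\}^{\Delta+1}$ and two copies of each even-parity string. Let $\F$ consist of the relations $R_{ij}=\{(x,y):x_i=y_j\}$ for $1\le i,j\le\Delta+1$.

Any $\Delta$ coordinates of a uniformly random element of $D$ are independent uniform bits. In a $\Delta$-gadget, each variable uses at most $\Delta$ coordinates, and the constraints are equalities between these bits. So the signature is a positive constant times the indicator of a system of equalities among bits of the terminals. In any matrix of such a function, two rows are equal or have disjoint supports. Hence $\F$ is $\Delta$-balanced.

Now take a variable $z$, terminals $y^{(1)},\dots,y^{(\Delta+1)}$, and the constraints $R_{i1}(z,y^{(i)})$. The signature is $2$ if the first bits of the terminals have even parity, and $1$ otherwise. Its matrix with rows indexed by $y^{(1)}$ contains $\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)$, so it is not block-rank-$1$.
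\end{proof}

Below the bounds in Theorems~\ref{t:main} and \ref{t:real} lie the Holant problems, in which every variable has degree exactly $2$. The case $\Delta=2$ is a Holant problem with one extra unary function.

For real weights, the case $\Delta=3$ already includes every real Holant problem. Given $\F$, use the domain $D\times\{\pm1\}$ and replace each $f$ by $s_1\cdots s_r\,f(x_1,\dots,x_r)$, where $(x_i,s_i)$ is the $i$th argument. An instance with a variable of degree $1$ or $3$ then has value $0$. An instance with $n$ variables, all of degree $2$, has $2^n$ times its original value. Holant problems have been classified on the Boolean domain \cite{LMW}. To our knowledge they are open on general domains, and we do not settle them here.

\end{document}
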